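\documentclass[a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Dp}{\mathcal{D}'}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Floc}{\mathcal{F}_{\mathrm{loc}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eV}{e_\otimes^{iV/\hbar}}

\begin{document}

\title[Dimensional renormalization on curved spacetimes]{\textbf{Dimensional renormalization and the quantum action principle on curved spacetimes.}}
\author{Claude}
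\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct dimensional regularization, to all loop orders, on an arbitrary smooth globally hyperbolic spacetime $M$. In the first part we show that the Feynman amplitudes of $M\times\R^k$ define distributions on the configuration spaces of $M$ which are meromorphic in $k\in\C$. In the second part we show that the counterterms of minimal subtraction are universal polynomials in the curvature, and that the resulting time ordered products are causal, unitary and locally covariant. We then prove that they obey the quantum action principle for all local variations of the fields, a result due to Breitenlohner and Maison in Minkowski space. As a consequence, the Slavnov--Taylor identities of Yang--Mills theory hold in this scheme, in every dimension, without symmetry restoring counterterms.
\end{abstract}

\maketitle
\tableofcontents

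\section*{Introduction.}

Most computations in gauge theory are done by \emph{dimensional regularization} \cite{BG,tHV}. One adds $k$ flat dimensions to spacetime, lets $k$ become complex, and removes the poles at $k=0$. The method owes its success to the fact that it respects symmetries. The precise statement is the \emph{quantum action principle}, proved in Minkowski space by Breitenlohner and Maison \cite{BM}. For a local infinitesimal change of variables $\phi\mapsto\phi+\epsilon X(\phi)$, the formal identity
\begin{equation*}
\int \mathcal{D}\phi\ \Big\langle X(\phi),\frac{\delta S}{\delta\phi}\Big\rangle\, e^{iS/\hbar}=0
\end{equation*}
remains true after minimal subtraction, provided $S$ is the action of the enlarged spacetime. The proof is written in momentum space.

On a curved Lorentzian spacetime there is no momentum space, no preferred state and in general no Wick rotation. Renormalization is then understood, following Epstein and Glaser, as an extension problem for distributions. Brunetti--Fredenhagen \cite{BF} and Hollands--Wald \cite{HW} proved that this problem has solutions. Dang \cite{Dang} asked what the analytic methods of physicists mean in this setting. On convex analytic spacetimes he renormalized by multiplying each propagator by a complex power of the world function. Related schemes are due to D\"utsch--Fredenhagen--Keller--Rejzner \cite{DFKR} in Minkowski space, to G\'er\'e--Hack--Pinamonti \cite{GHP} for scalar fields on four dimensional curved spacetimes, and to Dang--Zhang \cite{DZ} on Riemannian manifolds. All these schemes deform the propagators and keep the measure fixed. As is pointed out in \cite{DFKR}, gauge invariance is lost in the process.

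Dimensional regularization proper has long been used on Riemannian backgrounds, see in particular L\"uscher \cite{Lu}. In general treatments such as \cite{BBHSS}, the existence of an invariant regularization with local counterterms is a hypothesis. In the rigorous Lorentzian theory, the action principle is called the master Ward identity \cite{DB}, and it is known to hold up to a local anomaly term \cite{BD,Ho,FR}. This term has to be removed separately for each theory. Hollands \cite{Ho} did so for four dimensional Yang--Mills theory by means of BRST cohomology.

Let $M$ be any smooth globally hyperbolic spacetime of dimension $d\geqslant2$. Our aim is to show that:
\begin{itemize}
\item the Feynman amplitudes of $M\times\R^k$ make sense for complex $k$;
\item minimal subtraction of their poles is a renormalization in the sense of Epstein and Glaser;
\item this renormalization satisfies the action principle exactly.
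\end{itemize}

\subsubsection*{Contents of the paper.}
The first part is analytic. We take a Fourier transform in the extra dimensions only, so that an extra momentum $p$ shifts the squared mass by $p^2$. Section 1 recalls Wilson's integral over such momenta \cite{Wi,Co}. Section 2 studies the Feynman propagator of $M$ as a function of the mass. Section 3 gives a normal form for the phase of a Feynman integral, uniformly in the ratios of the Schwinger parameters. In section 4 we deduce:

\begin{mainthm}\label{A}
The amplitude of a connected Feynman diagram with $n$ vertices and $L$ loops is a meromorphic function of $k\in\C$ with values in $\Dp(M^n)$. At each pole, $(d+k)L'\in2\mathbb Z$ for some $1\leqslant L'\leqslant L$.
\end{mainthm}

In the second part we consider fields with a normally hyperbolic equation $P\phi=0$, which are scalars, vectors or forms with respect to the extra dimensions. Ghosts are allowed. Sections 5 and 6 prove:

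\begin{mainthm}\label{B}
The counterterms of minimal subtraction are local. Their coefficients are universal polynomials in the curvatures, the potential and their covariant derivatives. They depend neither on the choice of Feynman propagator nor on the unit of mass. The renormalized time ordered products $T$ are causal, field independent, unitary and locally covariant, satisfy the microlocal spectrum condition, and scale almost homogeneously.
\end{mainthm}

Let $\hat S_0$ be the free action on $M\times\R^k$, and let $X\cdot F$ be the derivative of a functional $F$ along $X$. Our main result is proved in section 7:

\begin{mainthm}\label{C}
For every compactly supported local interaction $V$ and every compactly supported local vector field $X$,
\begin{equation}\label{QAP}
T\big(\eV\otimes X\cdot(\hat S_0+V)\big)=-\int_M\big\langle T\big(\eV\otimes X(x)\big),P\phi(x)\big\rangle\,dx .
\end{equation}
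\end{mainthm}

The right hand side vanishes on solutions. So a symmetry which persists in $d+k$ dimensions has no anomaly. A single scheme works for all such symmetries and all interactions, power counting renormalizable or not, and no cohomology has to be computed. Section 8 adds Dirac fields.

Several tools come from flat space: Hepp's sectors \cite{He}, Speer's auxiliary analytic parameters \cite{Sp}, Veltman's largest time argument \cite{Ve}, and the remark that a product of pure poles is a pure pole \cite{Co}. Sectors and spanning trees were used on Riemannian manifolds in \cite{DZ}. Our half space bound on wave front sets plays the role of the polarized sets of \cite{Dang}.

\subsubsection*{What is left open.}
We do not treat a dynamical metric; the obstacle is explained after Lemma \ref{nok}. We do not examine the axioms of \cite{HW,HW2} on variations of the background, namely smoothness, analyticity and perturbative agreement. For Dirac fields we prove all the above statements except unitarity.

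\section*{Part I: analytic continuation in the dimension.}

The metric $g$ has signature $(-,+,\dots,+)$, and $\tau$ is a Cauchy temporal function on $M$. We write $\eta$ for the Minkowski form and $\mathbf\Gamma$ for Euler's function. Bundle indices are suppressed.

\section{Integration in complex dimension.}

\subsection{Wilson's integral and trace.}
Let $\R^\infty=\bigcup_N\R^N$, with orthonormal basis $(e_a)$. An \emph{invariant function} is a function of finitely many vectors of $\R^\infty$ which is invariant under every $O(N)$. Smoothness and growth conditions always refer to the restrictions to each $\R^N$. The tempered distribution
$$\rho_\alpha(r)=\pi^{\alpha/2}|r|^{\alpha-1}/\mathbf\Gamma(\alpha/2)$$
on $\R$ is entire in $\alpha$, and $\rho_0=\delta$.

Let $q$ be a list of vectors of $\R^N$. For an invariant function $F(\ell,q)$ of Schwartz class in $\ell$, and an invariant function $F(w,w',q)$ bilinear in $(w,w')$, set
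\begin{align*}
\int d^k\ell\,F(\ell,q)&=\int_{\R^N}\big\langle\rho_{k-N}(r),F(\ell'+re_{N+1},q)\big\rangle\,d\ell',\\
\tr F(q)&=\sum_{a\leqslant N}F(e_a,e_a,q)+(k-N)F(e_{N+1},e_{N+1},q).
\end{align*}
These expressions do not change when $N$ is increased. For the trace this follows from invariance. For the integral, use polar coordinates in the plane $(e_{N+1},e_{N+2})$ when $\re k$ is large, and continue in $k$. Both results are therefore invariant functions of $q$. We shall use three properties.
\begin{enumerate}
\item[(D1)] For fixed $N$, a finite composition of these operations pairs $F(\cdot,q)$ with a tempered distribution which is entire in $k$ and independent of $q$.
\item[(D2)] If $k\in\mathbb N$ and $q$ lies in $\R^k$, they are the ordinary integral and trace in $\R^k$ (take $N=k$). In particular, for $k=0$ and $q=0$ the integral is evaluation at $\ell=0$ and the trace is zero.
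\item[(D3)] Let $a$ be a symmetric $L\times L$ matrix with $\re a>0$, and let the $b_i$ be complex combinations of the vectors $q$. Then
$$\int\prod_i d^k\ell_i\ e^{-\sum a_{ij}\ell_i\cdot\ell_j-2\sum b_i\cdot\ell_i}=\Big(\frac{\pi^L}{\det a}\Big)^{k/2}e^{\sum (a^{-1})_{ij}b_i\cdot b_j}.$$
Inserting a polynomial in the scalar products multiplies the result by a polynomial in $k$, the entries of $a^{-1}$, and the scalar products of the vectors $q$ and $(a^{-1}b)_i$.
\end{enumerate}
The formula in (D3) follows from the case $L=1$ by iteration. The last assertion follows by differentiating in $a$ and $b$.

\subsection{Diagrams.}
A \emph{leg} of rank $r\geqslant0$ carries a momentum and $r$ polarization vectors, all in $\R^\infty$. A \emph{numerator} on a finite set of legs is a polynomial in the scalar products of these vectors, multilinear and alternating in the polarizations of each leg. It is considered on the subspace where the momenta add up to zero.

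A \emph{diagram} $\Gamma$ has a finite set $\sV$ of vertices, each with a set of legs and a numerator. It has a set $\sE$ of edges, which are disjoint pairs of legs of equal rank, carrying opposite momenta $\pm p_e$. Multiple edges and self-loops are allowed, and the graph is assumed connected. We write $L(\Gamma)$ for the number of loops and $q$ for the vectors of the unpaired legs.

A subset $\gamma\subset\sE$ defines diagrams $\gamma_1,\dots,\gamma_c$, the connected components of $(\sV,\gamma)$. Suppose we are given an invariant function $u_j$ of the unpaired legs of each $\gamma_j$, multilinear in the polarizations, and a function $G_e$ on $[0,\infty)$ for each edge. Choose a spanning tree of the contracted graph $\Gamma/\gamma$. The momenta $\ell_i$ of its remaining edges, together with $q$, determine all $p_e$ for $e\notin\gamma$. Set
\begin{equation}\label{I}
I_{\Gamma,\gamma}(u)=\int\prod_{i=1}^{L(\Gamma/\gamma)}\frac{d^k\ell_i}{(2\pi m_0)^k}\ \prod_{e\notin\gamma}G_e(p_e^2)\ \tr_{\sE\setminus\gamma}(u_1\cdots u_c).
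\end{equation}
Here $m_0>0$ is the unit of mass. On an edge of rank $r$, the trace pairs the polarizations of the two legs in order and divides by $r!$.

\begin{lemm}\label{fubini}
Let the $u_j$ be numerators and the $G_e$ be Schwartz functions. Then \eqref{I} depends neither on the tree nor on the order of the operations, and for $\gamma\subset\gamma'$,
\begin{equation}\label{nested}
I_{\Gamma,\gamma}(u)=I_{\Gamma,\gamma'}\Big(\big(I_{\gamma'_j,\gamma\cap\gamma'_j}(u)\big)_j\Big).
\end{equation}
For bounded $k$ and fixed $N$, there is $\nu$ such that the same holds for all $G_e$ of class $C^\nu$ whose derivatives of order $\leqslant\nu$ are $O(\mu^{-\nu})$ as $\mu\to\infty$.
\end{lemm}
\begin{proof}
By (D1), all these expressions are continuous multilinear forms in $(G_e)$ for one Schwartz norm. The exponentials $e^{-s\mu}$, $s>0$, span a dense subspace of $\mathcal S[0,\infty)$, because the Laplace transform is injective on its dual. So we may assume $G_e(\mu)=e^{-s_e\mu}$. By (D3), each expression is then $c^k$ times a polynomial in $k$, with $c>0$. By (D2) and Fubini's theorem the expressions agree at all large integers. Hence they agree identically.
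\end{proof}

\section{The Feynman propagator as a function of the mass.}

\subsection{A half space bound for wave front sets.}
We write $\Dp_\Lambda$ for the distributions with wave front set in a closed cone $\Lambda$, with the normal topology. Under H\"ormander's conditions on the cones, pull-back and push-forward are continuous, and tensor product and multiplication are hypocontinuous \cite{BDH}. These operations thus preserve boundedness, as well as smooth or holomorphic dependence on parameters. For a set bounded in $\Dp$, boundedness in $\Dp_\Lambda$ can be tested in a conic neighborhood of each point outside $\Lambda$.

An \emph{admissible pair} $(O,f)$ is a relatively compact, causally convex open set $O\subset M$, together with $f\in C^\infty(O)$ whose Hessian is positive on nonzero causal vectors. Every compact set lies in such an $O$, and $f=e^{-C\tau}$ is admissible for large $C$. Fix an admissible pair. On $T^*O^{\sV}$ minus the zero section, set
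$$\varepsilon(x,\xi)=\sum_{v\in\sV}\langle\xi_v,\nabla f(x_v)\rangle,\qquad\Lambda=\{\varepsilon\geqslant0\}.$$
The spaces $\Dp_\Lambda$ are stable under tensor products, differential operators and push-forward by diagonal embeddings. They are also stable under multiplication by $\Dp_{\Lambda'}$ for any closed cone $\Lambda'\subset\{\varepsilon>0\}$, since $\Lambda+\Lambda'\subset\{\varepsilon>0\}$.

\begin{defi}
A function of $\mu\geqslant0$ with values in distributions is \textbf{soft} if it is of Schwartz class with values in $\Dp_{\Lambda'}$, for some closed cone $\Lambda'\subset\{\varepsilon>0\}$. It is \textbf{smoothing} if it is of Schwartz class with values in $C^\infty$.

A smooth invariant function $u(q)$ with values in $\Dp_\Lambda$ is \textbf{tempered} if each derivative is bounded in $\Dp_\Lambda$ after division by some power of $1+|q|$. For holomorphic families we require these bounds locally uniformly in the parameters.
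\end{defi}

\subsection{Feynman families.}
Let $P=-g^{ab}\nabla_a\nabla_b+\text{(potential)}$ act on a real vector bundle over $M$. Assume that $P$ is formally selfadjoint for a nondegenerate graded symmetric bilinear form. On $M\times\R$ let $\hat P=P-\partial_z^2$, with retarded and advanced Green operators $\hat\Delta^R,\hat\Delta^A$.

The \emph{Feynman relation} of a spacetime consists of the conormal of the diagonal and the positive multiples of the covectors
\begin{equation}\label{feynrel}
\big(c(0),c(1);-\dot c(0)^\flat,\dot c(1)^\flat\big),
\end{equation}
where $c$ is a nonconstant null geodesic. We recall the following facts from \cite[\S6.5--6.6]{DH} and \cite{Ra}; see \cite{IS} for bundles. Modulo smooth kernels, $i\hat P$ has a unique parametrix $\hat G$ with wave front set in the Feynman relation of $M\times\R$. On the wave front set of $\hat\omega=\hat G+i\hat\Delta^A$, the first covector is dual to a nonzero future null vector and the second to a nonzero past null vector. Finally, modulo smooth kernels,
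\begin{equation}\label{imag}
\hat G-\overline{\hat G}=-i(\hat\Delta^R+\hat\Delta^A).
\end{equation}

A kernel invariant under translations of $\R$ is written $\hat G(x,y,z)$, where $z$ is the difference variable. We call it \emph{proper} if its support projects properly to $M^2$.

\begin{lemm}\label{exist}
One can choose $\hat G$ translation invariant, proper, even in $z$ and symmetric, so that $\hat P\hat G=-i\delta$ and \eqref{imag} hold exactly.
\end{lemm}
\begin{proof}
By uniqueness, the derivative of $\hat G$ under translations is smooth. Subtracting a smooth primitive makes $\hat G$ invariant. On its singular support $|z|$ is at most the Lorentzian distance between $x$ and $y$, which is continuous. So a cutoff makes $\hat G$ proper.

Let $\mathcal E_x$ solve $\hat P_xw=r$ with zero Cauchy data on $\{\tau(x)=0\}$, and define $\mathcal E_y$ in the same way. By finite propagation speed these operators preserve smooth proper kernels. Subtract $\mathcal E_x(\hat P_x\hat G+i\delta)$ from $\hat G$. For the new kernel, $r=\hat P_y\hat G+i\delta$ satisfies $\hat P_xr=0$. As $\mathcal E_y$ commutes with $\hat P_x$, subtracting $\mathcal E_yr$ gives a two-sided inverse. Now average over $z\mapsto-z$ and over transposition. Last, replace the imaginary part by $-\frac12(\hat\Delta^R+\hat\Delta^A)$, which changes $\hat G$ by a smooth proper bisolution.
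\end{proof}

For such a $\hat G$ we define a \textbf{Feynman family} $G(\mu)\in\Dp(M^2)$, $\mu\geqslant0$, by
$$G(p^2)=\int e^{-ipz}\hat G(x,y,z)\,dz,\qquad\text{so that}\qquad(P+\mu)G(\mu)=-i\delta .$$
We define $\omega(\mu)$ and $\Delta^{R/A}(\mu)$ likewise. Then $G(0)$ is a Feynman propagator of $M$ and $\omega(0)$ is the associated Hadamard bisolution. An even Schwartz function of $p$ is a Schwartz function of $p^2$. Hence two Feynman families differ by a smoothing term.

\subsection{Lines.}
Let $U$ be a causally convex open set inside a convex normal neighborhood. Let $\sigma(x,y)=g(\exp_x^{-1}y,\exp_x^{-1}y)$. A \emph{Schwinger kernel} on $U$ is a finite sum
$$K(s)=\sum D\big(s^{-d/2}e^{i\sigma/4s}a(s,x,y)\big),$$
where the $D$ are differential operators on $U^2$, and the $a$ are smooth for $s\geqslant0$ and vanish for $s\geqslant1$. Recall that, for a constant $c_d$,
\begin{equation}\label{fresnel}
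s^{-d/2}\int_{\R^d}e^{i\eta(u,u)/4s}\psi(u)\,du=c_d\,(e^{is\square}\psi)(0),
\end{equation}
and that the right hand side is smooth in $s\geqslant0$. Use normal coordinates and move the derivatives in $u$ onto the test function. It follows that integration against $K(s)$ in one variable takes test functions to smooth functions, smoothly in $s\geqslant0$ and in any parameters. In particular
$$H(\mu)=\int_0^\infty e^{-is\mu}K(s)\,ds$$
is a symbol of order $-1$ in $\mu$ with values in $\Dp(U^2)$.

\begin{defi}
A \textbf{line} is a smooth function $G:[0,\infty)\to\Dp(O^2)$ such that:
\begin{enumerate}
\item[(L1)] $G$ is soft outside the diagonal;
\item[(L2)] near each point of the diagonal $G=H+W$, where $W$ is smoothing and $H$ comes from a Schwinger kernel, the orders of the operators $D$ being bounded on $O$;
\item[(L3)] for every $\nu$ and all large $m$, $\partial_\mu^mG$ is $C^\nu$ in $(\mu,x,y)$, and its derivatives of order $\leqslant\nu$ are $O(\mu^{-\nu})$ locally uniformly on $O^2$.
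\end{enumerate}
\end{defi}

Differential operators on $O^2$ take lines to lines. Let $a_j(x,y)$ be the Hadamard--DeWitt coefficients of $P$. They solve the usual transport equations \cite{BGP}, and their covariant derivatives on the diagonal are universal polynomials in the curvatures, the potential and their covariant derivatives. By Borel's lemma choose $a\sim\sum a_j(is)^j$, and set
\begin{equation}\label{K}
K(s)=i(4\pi is)^{-d/2}e^{i\sigma/4s}a(s,x,y).
\end{equation}
Then $K(0)=\delta$, and $\varrho=(\partial_s+iP_x)K$ is smooth and flat at $s=0$. Therefore
\begin{equation}\label{param}
(P+\mu)H=-i\delta-iB,\qquad B(\mu)=\int_0^\infty e^{-is\mu}\varrho(s)\,ds,
\end{equation}
and $B$ is smoothing.

\begin{prop}\label{line}
A Feynman family is a line for every admissible pair, with Schwinger kernel \eqref{K}. The family $\omega$ satisfies \emph{(L3)}. For $f=e^{-C\tau}$ it is of Schwartz class with values in $\Dp_{\Lambda'}(O^2)$, where $\Lambda'$ is a closed cone on which $\langle\xi_y,\nabla f(y)\rangle>0$.
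\end{prop}
\begin{proof}
Write covectors at $(x,y,z)$ as $(\xi_x,\xi_y,\zeta)$.

\emph{Step 1: (L1).} Over $x\neq y$, the component $(\xi_x,\xi_y)$ of a point of $WF(\hat G)$ is a positive multiple of \eqref{feynrel}, where $c$ is a nonconstant \emph{causal} geodesic of $M$. This geodesic stays in $O$, and the value of $\varepsilon$ on \eqref{feynrel} is
$$(f\circ c)'(1)-(f\circ c)'(0)=\int_0^1\operatorname{Hess}f(\dot c,\dot c)>0 .$$
By properness these components form a closed cone $\Lambda'\subset\{\varepsilon>0\}$. After localizing in $(x,y)$, the Fourier transform of $z^j\hat G$ decreases rapidly in $(\xi_x,\xi_y,p)$ whenever $(\xi_x,\xi_y)$ stays in a closed cone disjoint from $\Lambda'$, or is small compared to $p$. Hence $G(p^2)$ is Schwartz in $p$ with values in $\Dp_{\Lambda'}$. The same argument gives the last assertion on $\omega$.

\emph{Step 2: (L2).} The inverse Fourier transform of $H(p^2)$ is
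$$\hat H=\int_0^\infty(4\pi is)^{-1/2}e^{iz^2/4s}K(s)\,ds .$$
This is an oscillatory integral with phase $(\sigma+z^2)/4s$ and a symbol in $1/s$. So it is of Schwartz class as $|z|\to\infty$. Away from $\{x=y,z=0\}$ its wave front set consists of positive multiples of $d(\sigma+z^2)$ over $\sigma+z^2=0$. In normal coordinates centered at $y$ the phase does not depend on $y$, so over $\{x=y,z=0\}$ the wave front set is conormal.

Thus $WF(\hat G-\hat H)$ lies in the Feynman relation, and $\hat P_x(\hat G-\hat H)$ is smooth by \eqref{param}. A bicharacteristic of $\hat P_x$ which meets the Feynman relation leaves it when $(x,z)$ passes through $(y,0)$. By propagation of singularities, $\hat G-\hat H$ is smooth. It is even and Schwartz in $z$, which proves (L2).

\emph{Step 3: (L3).} Near the diagonal this follows from (L2), since $s^mK(s)$, extended by zero to $s\leqslant0$, is arbitrarily regular for large $m$. Let $u_m$ be the inverse Fourier transform of $(\partial_\mu^mG)(p^2)$. Then
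$$2\partial_zu_{m+1}=zu_m,\qquad\hat P_xu_{m+1}=-(m+1)u_m .$$
As $zu_m$ is odd, the first equation shows by induction that $u_m$ is proper. It also shows that $WF(u_m)$ lies in the Feynman relation. Indeed any other singularity has $\zeta=0$ and propagates along a line parallel to the $z$ axis. The Feynman relation meets $\{\zeta=0\}$ only at $z=0$, so the singularity would reach infinity.

Now apply propagation of Sobolev regularity \cite[\S6.1]{DH}, \cite{IS} to the second equation. The bicharacteristics in the Feynman relation reach the diagonal inside $O^2\times\R$. So if $u_m\in H^{s-1}_{\rm loc}(O^2\times\R)$ and $u_{m+1}$ is $H^s$ near $x=y$, then $u_{m+1}\in H^s_{\rm loc}(O^2\times\R)$. The regularity of $u_m$ therefore tends to infinity, which gives (L3).

Finally $\partial_\mu^m\Delta^A$ is the Fourier transform of the proper kernel $(-1)^mm!(\hat\Delta^A)^{m+1}$. This operator maps $H^s_{\rm comp}$ to $H^{s+m+1}_{\rm loc}$ for all $s$. So $\Delta^A$ and $\omega$ satisfy (L3).
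\end{proof}

\subsection{Definition of the amplitudes.}
For a line $G$ and $\re\lambda>-1$, consider the fractional derivative $G^\lambda=(-\partial_\mu)^\lambda G$:
$$G^\lambda(\mu)=\frac1{\mathbf\Gamma(m-\lambda)}\int_0^\infty r^{m-\lambda-1}(-\partial_\mu)^mG(\mu+r)\,dr,\qquad m\in\mathbb N,\ m>\re\lambda .$$
It is independent of $m$ and holomorphic in $\lambda$, and $G^0=G$. It is bounded in $\Dp$ with all its $\mu$ derivatives. The operation preserves soft functions and smoothing functions, and
$$H^\lambda(\mu)=\int_0^\infty(is)^\lambda e^{-is\mu}K(s)\,ds .$$

From now on each edge $e$ of a diagram carries a line $G_e$, in the variables $x_v,x_{v'}$ of its two ends, and a parameter $\lambda_e$. We write $I^\lambda_{\Gamma,\gamma}$ for \eqref{I} formed with the $G_e^{\lambda_e}$. The \textbf{amplitude} $A_\Gamma(k,\lambda)$ is $I^\lambda_{\Gamma,\emptyset}$ applied to the numerators of the vertices. By (L3) and Lemma \ref{fubini}, it is a continuous function on $O^\sV$ when all $\re\lambda_e$ are large. For integer $k$ it is then a convergent Feynman integral over the momenta of $\R^k$. The parameters $\lambda$ will be set to zero \emph{before} any pole is subtracted.

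\section{Amplitudes near the small diagonal.}

A \textbf{local kernel} is a finite sum of products of a numerator and a distribution
$$\varphi\longmapsto\int c(x)\cdot(\nabla^{j_1}\otimes\dots\otimes\nabla^{j_n}\varphi)(x,\dots,x)\,dx$$
with $c$ smooth. It is \textbf{geometric} if the $c$ are universal polynomials in the curvatures of $g$ and $\nabla$, the potential, and their covariant derivatives.

Below, \emph{meromorphic} refers to the domain $k\in\C$, $\re\lambda_e>-1$. It means that the function becomes holomorphic, locally, after multiplication by finitely many equations of hyperplanes
\begin{equation}\label{poles}
\sum_{e\in\gamma}\lambda_e-\frac{d+k}2L(\gamma)\in\mathbb Z,\qquad\gamma\subset\sE,\quad L(\gamma)\geqslant1 .
\end{equation}
None of these hyperplanes contains $\{\lambda=0\}$.

\begin{prop}\label{local}
Suppose each line of $\Gamma$ comes from a Schwinger kernel $K_e$ on a neighborhood $U$ of $x_0$. After shrinking $U$ the following holds.
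\begin{enumerate}
\item $A_\Gamma$ extends meromorphically as a tempered function with values in $\Dp(U^\sV)$.
\item The same tempered bounds hold for the wave front seminorms in a conic neighborhood of any point $(x,\dots,x;\xi)$ with $\sum_v\xi_v\neq0$.
\item Let $\chi\in C_c^\infty[0,1)$ equal $1$ near $0$, and replace each $K_e$ by $\chi(s/\theta)K_e$. At $\lambda=0$, and uniformly for $k$ on a small circle around $0$, the amplitude has an asymptotic expansion
$$(\theta m_0^2)^{-kL(\Gamma)/2}\sum_{j\geqslant j_0}\theta^{j/2}A_{\Gamma,j}(k),\qquad\theta\to0 .$$
Each $A_{\Gamma,j}$ is a finite combination of local kernels with coefficients meromorphic in $k$, and is independent of $m_0$. These kernels are geometric if the $K_e$ are covariant derivatives of \eqref{K}.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the extra momenta.} Multiply each line by $e^{-\delta\mu}$, apply (D3), and let $\delta\to0$. The Gaussian integrals are bounded by a negative power of $\min s_e$, uniformly in $\delta$. So for large $\re\lambda$ and a test function $\varphi$,
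$$\langle A_\Gamma,\varphi\rangle=\int_{[0,1]^{\sE}}\prod_e(is_e)^{\lambda_e}\ \Omega(s)\,J(s)\,ds,\qquad J(s)=\Big\langle\prod_eK_e(s_e),\varphi\Big\rangle,$$
where $\Omega(s)$ is the limit of $I_{\Gamma,\emptyset}$ on the functions $e^{-(\delta+is_e)\mu}$.

It suffices to treat the sector $s_1\leqslant\dots\leqslant s_m$, where $m=|\sE|$. Put $s_e=t_et_{e+1}\cdots t_m$. Smoothness in $t$ will mean smoothness on the closed cube $[0,1]^m$. Let $L_j$ be the number of loops of the subgraph $\{1,\dots,j\}$. Build a spanning tree $\mathsf T$ by running through the edges in increasing order and keeping those which close no loop. The tree path between the ends of $e$ then uses only edges $\leqslant e$, and
$$\prod_{e\notin\mathsf T}s_e=\prod_jt_j^{L_j}.$$

Take the $p_e$, $e\notin\mathsf T$, as loop momenta. A tree edge $j$ has momentum $q_j+\sum_ec_{je}p_e$, where $q_j$ is external and $c_{je}=0$ unless $j<e$. With $S=\operatorname{diag}(s_e)_{e\notin\mathsf T}$, the data of (D3) are $a=iSa'$ and $b=iSb'$, where
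$$a'_{ee'}=\delta_{ee'}+\sum_{j\in\mathsf T}\frac{s_j}{s_e}c_{je}c_{je'},\qquad b'_e=\sum_{j\in\mathsf T}\frac{s_j}{s_e}c_{je}q_j .$$
These are polynomials in $t$. Moreover $\det a'\geqslant1$, because $Sa'\geqslant S$. So $a^{-1}b$ and $a^{-1}S$ are smooth, and
\begin{equation}\label{Omega}
\Omega=m_0^{-kL(\Gamma)}\prod_jt_j^{-(k/2+n)L_j}\ \Omega_0(t,k,q)\ e^{-it_m\mathcal Q(t,q)} .
\end{equation}
Here $n\in\mathbb N$, $\Omega_0$ is entire in $k$ and polynomial in $q$, $\mathcal Q$ is a real quadratic form in $q$, and both are smooth in $t$.

\emph{Step 2: a Morse lemma with several scales.} Let $x$ be the position of one vertex. Place the others in normal coordinates centered at $x$, and let $u_j\in\R^d$ be the difference of coordinates along the tree edge $j$. The difference along an edge $e$ is $y_e=\sum_{j\leqslant e}\epsilon_{ej}u_j$, with $\epsilon_{ej}\in\{0,\pm1\}$. By Taylor's formula, $\sigma_e=\beta_e(x,u)(y_e,y_e)$, where $\beta_e$ is a smooth symmetric form and $\beta_e(x,0)=\eta$. Hence
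$$\Phi:=\sum_e\frac{\sigma_e}{s_e}=\sum_{i,j\in\mathsf T}\mathbf B_{ij}(u_i,u_j),\qquad\mathbf B_{ij}=\sum_e\epsilon_{ei}\epsilon_{ej}\frac{\beta_e}{s_e}.$$
This block matrix has two properties:
\begin{itemize}
\item $s_{\max(i,j)}\mathbf B_{ij}$ is smooth in $(t,x,u)$;
\item at $u=0$ it equals $\mathbf b(t)\otimes\eta$, with $\mathbf b\geqslant\operatorname{diag}(1/s_j)$.
\end{itemize}
Let $l$ be the first edge of $\mathsf T$. For small $u$ the block $s_l\mathbf B_{ll}$ is invertible, so $\mathbf B_{ll}^{-1}\mathbf B_{lj}$ is smooth. Complete the square with $u_l'=u_l+\sum_{j>l}\mathbf B_{ll}^{-1}\mathbf B_{lj}u_j$. The remaining matrix is $\mathbf B_{ij}-\mathbf B_{il}\mathbf B_{ll}^{-1}\mathbf B_{lj}$. It has the first property, because the new term is $s_l/(s_is_j)$ times a smooth function. It has the second, because the Schur complement of $\mathbf b$ is obtained by minimizing over one variable. By induction,
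$$\Phi=\sum_{j\in\mathsf T}s_j^{-1}\beta_j'(t,x,u)(u_j',u_j'),$$
where $\beta'_j$ is smooth and $\beta_j'(t,x,0)=c_j(t)\eta$ with $c_j\geqslant1$. Set $\tilde u_j=(\eta^{-1}\beta'_j)^{1/2}u_j'$, using the power series of the square root at $c_j$. Then
\begin{equation}\label{morse}
\Phi=\sum_{j\in\mathsf T}\frac{\eta(\tilde u_j,\tilde u_j)}{s_j}.
\end{equation}
The map $u\mapsto\tilde u$ is smooth in $(t,x)$. Its differential at $0$ is triangular, invertible, and depends only on $t$. By compactness of the cube, it is a diffeomorphism on a neighborhood of $0$ independent of $t$. We shrink $U$ accordingly.

\emph{Step 3: the positions.} Write $K_e=s^{-d/2-n'}e^{i\sigma/4s}\tilde a_e$, with $n'\in\mathbb N$ and $\tilde a_e$ smooth. In the variables $(x,\tilde u)$, let $\psi(t,\tilde u)$ be the integral over $x$ of $\varphi\prod\tilde a_e$ times the Jacobian. By \eqref{fresnel} and \eqref{morse},
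\begin{equation}\label{J}
J=\prod_jt_j^{-dL_j/2-n_j}\ J_0(t),\qquad J_0=c_d^{|\mathsf T|}\big(e^{i\sum_{j\in\mathsf T}s_j\square_j}\psi\big)(t,0),
\end{equation}
with $n_j\in\mathbb N$. The function $J_0$ is smooth and depends continuously on $\psi$.

Suppose $L_j=0$, and let $t_j\to0$ with the other $t_i$ fixed and positive. The edges $e>j$ contribute fixed smooth functions. The edges $e\leqslant j$ form a forest. Integrating over its leaves one after another shows, by the remark following \eqref{fresnel}, that $J$ stays bounded. So $J_0$ is divisible by $t_j^{n_j}$. After this division we have $n_j=0$ whenever $L_j=0$.

\emph{Step 4: continuation.} The sector contributes
\begin{equation}\label{sector}
m_0^{-kL(\Gamma)}\int_{[0,1]^m}\prod_jt_j^{\alpha_j-1}\,\Psi(t)\,dt,\qquad\alpha_j=\sum_{e\leqslant j}(\lambda_e+1)-\frac{d+k}2L_j-nL_j-n_j,
\end{equation}
where $\Psi=i^{\sum\lambda_e}\,\Omega_0\,e^{-it_m\mathcal Q}J_0$ is smooth. Integration by parts continues \eqref{sector}, with poles only where some $\alpha_j$ is a nonpositive integer. If $L_j=0$, then $\re\alpha_j>0$. So the poles are among \eqref{poles}. On a compact set of parameters only finitely many derivatives of $\Psi$ are used. They grow polynomially in $q$ because $\mathcal Q$ is real. This proves (1).

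For (2), take for $\varphi$ a cutoff function times $e^{-i\sum\xi_v\cdot x_v}$ in a chart. In the variables $(x,\tilde u)$, the $x$ gradient of this phase at $\tilde u=0$ is $\sum\xi_v$. So if the support and the cone of $\xi$ are small, $\psi$ is $O(|\xi|^{-\infty})$ with all its derivatives.

\emph{Step 5: the expansion.} Insert the cutoffs and substitute $t_m\mapsto\theta t_m$. At $\lambda=0$, \eqref{sector} becomes
$$m_0^{-kL(\Gamma)}\theta^{\alpha_m}\int_{[0,1]^m}\prod_jt_j^{\alpha_j-1}\prod_e\chi(s_e)\ \Psi(t_1,\dots,t_{m-1},\theta t_m)\,dt,$$
where $\alpha_m+kL(\Gamma)/2\in\frac12\mathbb Z$. Now apply Taylor's formula in $\theta$. Every $s_e$ is divisible by $t_m$. So by \eqref{Omega} and \eqref{J}, each Taylor coefficient is a polynomial in $q$ and involves finitely many derivatives of $\psi$ at $\tilde u=0$. It is therefore local.

The linear part of $u\mapsto\tilde u$ depends only on $t$. Hence these derivatives are polynomials in the Taylor coefficients of $\sigma$, of the volume density and of the $\tilde a_e$, with universal smooth functions of $t$ as coefficients. For covariant derivatives of \eqref{K}, computed in a frame parallel along the geodesics from $x$, all these Taylor coefficients are geometric. This proves (3).
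\end{proof}

\section{The meromorphic continuation Theorem.}

Away from the small diagonal, some edges join distinct points. The next lemma shows that such edges create no pole, and that at $k=0$ no extra momentum flows through them.

\begin{lemm}\label{soft}
Let $\gamma\subset\sE$, and suppose that all lines outside $\gamma$ are soft on an open set $\mathcal U\subset O^\sV$. Let the $u_j$ be tempered with values in $\Dp_\Lambda$ on the configuration spaces of the $\gamma_j$. Then $I^\lambda_{\Gamma,\gamma}(u)$ is defined and tempered with values in $\Dp_\Lambda(\mathcal U)$. It is holomorphic in $(k,\lambda)$ wherever the $u_j$ are. At $k=0$, $\lambda=0$ and $q=0$ it equals
$$\prod_{e\notin\gamma}G_e(0)\cdot\big(u_1(0)\otimes\dots\otimes u_c(0)\big).$$
\end{lemm}
\begin{proof}
The tensor product of the $u_j$ is tempered with values in $\Dp_\Lambda$. We can multiply it by the soft factors one at a time and stay in $\Dp_\Lambda$. Each loop momentum is the momentum of a soft edge. So every derivative of the integrand is bounded in $\Dp_\Lambda$ by $(1+|\ell|)^{-\nu}(1+|q|)^{\nu'}$ for all $\nu$, with $\nu'$ independent of $\nu$. Now apply (D1) and (D2). If an edge outside $\gamma$ has positive rank, both sides of the last assertion vanish.
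\end{proof}

For large $\re\lambda$ the soft factors are of class $C^\nu$. Their H\"ormander product with a distribution of order $\leqslant\nu$ is then the elementary product, as one sees by mollifying. So the two meanings of $I^\lambda_{\Gamma,\gamma}$ agree.

\begin{thm}\label{mero}
For every diagram, $A_\Gamma(k,\lambda)$ extends meromorphically as a tempered function with values in $\Dp_\Lambda(O^\sV)$. So does $I^\lambda_{\Gamma,\gamma}(u)$ when the $u_j$ are local kernels, its poles being given by \eqref{poles} for $\Gamma/\gamma$.
\end{thm}
\begin{proof}
We use induction on $|\sE|$; there is nothing to prove if $\sE=\emptyset$. Suppose first that some line is soft near a given point of $O^\sV$. Let $\gamma$ be the set of the other edges. By \eqref{nested}, $A_\Gamma=I^\lambda_{\Gamma,\gamma}((A_{\gamma_j})_j)$ for large $\re\lambda$. The induction hypothesis and Lemma \ref{soft} give the claim near this point. Since $\Gamma$ is connected, (L1) shows that this covers every point outside the small diagonal.

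Near a point of the small diagonal, write $G_e=H_e+W_e$ and expand. Both $H_e$ and $W_e$ are lines there. The terms containing some $W_e$ fall under the first case. The remaining term is meromorphic in $\Dp$ by Proposition \ref{local}(1). Over the small diagonal, $\varepsilon<0$ implies $\sum\xi_v\neq0$. So the estimates outside $\Lambda$ follow from Proposition \ref{local}(2) there, and from the first case elsewhere.

In both cases the powers of $1+|q|$ and the orders of the poles depend neither on the point nor on the seminorm. The local continuations agree by uniqueness, and so they glue.

Finally, let the $u_j$ be local. By the Leibniz rule, $I^\lambda_{\Gamma,\gamma}(u)$ is a finite sum
\begin{equation}\label{leibniz}
\sum D\,\iota_*A_{\Gamma'} .
\end{equation}
Here $\iota$ is the diagonal embedding defined by $\gamma$, the $D$ are differential operators, and the $\Gamma'$ are diagrams on the graph $\Gamma/\gamma$ whose lines are derivatives of the $G_e$. These operations preserve $\Dp_\Lambda$.
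\end{proof}

We can now restrict to $\lambda=0$, and we then drop $\lambda$ from the notation. Exhausting $M$ by admissible sets proves \textbf{Theorem \ref{A}}.

\section*{Part II: minimal subtraction and symmetries.}

\section{Locality of the counterterms.}

Let $\pp$ denote the principal part at $k=0$. A \emph{pure pole} is a polynomial in $1/k$ without constant term. For a diagram without edges, let $C_\Gamma=R_\Gamma$ be its numerator. Otherwise define, by Bogoliubov's recursion,
$$\bar R_\Gamma=\sum_{\gamma\subsetneq\sE}I_{\Gamma,\gamma}\big((C_{\gamma_j})_j\big),\qquad C_\Gamma=-\pp\bar R_\Gamma,\qquad R_\Gamma=\bar R_\Gamma+C_\Gamma .$$
By Theorem \ref{mero} each step makes sense if the earlier counterterms are local. Then $R_\Gamma$ is holomorphic at $k=0$ and tempered with values in $\Dp_\Lambda$.

\begin{thm}\label{counter}
Let $\Gamma$ have at least one edge.
\begin{enumerate}
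\item $C_\Gamma$ is a pure pole whose coefficients are local kernels. It is independent of $m_0$, and it vanishes if one of the lines is smoothing.
\item If the lines are covariant derivatives of Feynman families, these kernels are geometric.
\item Let $\gamma\subset\sE$ and let $\mathcal U\subset O^\sV$ be open. Suppose that each edge outside $\gamma$ has a smoothing line, or has distinct endpoints throughout $\mathcal U$. Then $R_\Gamma=I_{\Gamma,\gamma}((R_{\gamma_j})_j)$ on $\mathcal U$.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $|\sE|$.

\emph{Step 1.} Let $\gamma\neq\sE$ be as in (3). By the induction hypothesis, the term of $\bar R_\Gamma$ indexed by $\gamma'$ vanishes on $\mathcal U$ unless $\gamma'\subset\gamma$. To each remaining term apply \eqref{nested}, first for large $\re\lambda$ and then, by Lemma \ref{soft}, at $\lambda=0$. Summing over $\gamma'\subset\gamma$ gives
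$$\bar R_\Gamma=I_{\Gamma,\gamma}\big((R_{\gamma_j})_j\big)\quad\text{on }\mathcal U .$$
By Lemma \ref{soft} this is holomorphic at $k=0$. So $C_\Gamma=0$ on $\mathcal U$, and (3) holds. In particular $C_\Gamma$ is supported on the small diagonal, and it vanishes if a line is smoothing.

\emph{Step 2.} The counterterm is multilinear in the lines. Near a point of the small diagonal we may therefore replace each $G_e$ by $H_e$, and then each $K_e$ by $\chi(s/\theta)K_e$. Both changes are smoothing, so no counterterm is affected. Apply Proposition \ref{local}(3) to the terms \eqref{leibniz} of $\bar R_\Gamma$, and take principal parts by Cauchy's formula. We obtain
$$C_\Gamma\sim\sum_{j\geqslant j_0}\theta^{j/2}\,\Pi_j\big(\log(\theta m_0^2)\big),\qquad\theta\to0 .$$
Each $\Pi_j$ is a polynomial. Its coefficients are local pure poles independent of $m_0$, and they are geometric in case (2). But $C_\Gamma$ does not depend on $\theta$. By uniqueness of asymptotic expansions, $\Pi_0$ is constant and $C_\Gamma=\Pi_0$.
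\end{proof}

The \textbf{renormalized amplitude} $\mathcal R_\Gamma\in\Dp(M^\sV)$ is the value of $R_\Gamma$ at $k=0$, $q=0$. In the situation of (3), Lemma \ref{soft} gives the factorization
\begin{equation}\label{factor}
\mathcal R_\Gamma=\prod_{e\notin\gamma}G_e(0)\cdot\big(\mathcal R_{\gamma_1}\otimes\dots\otimes\mathcal R_{\gamma_c}\big)\quad\text{on }\mathcal U .
\end{equation}
For a scalar diagram without self-loops and with numerators $1$, it follows that $\mathcal R_\Gamma$ extends the product $\prod G_e(0)$ to the diagonals.

\section{The time ordered products.}

\subsection{Fields and functionals.}
Fix finitely many $\mathbb Z/2$-graded bundles $E_0,E_1,\dots$ on $M$. Each has a bilinear form and an operator $P$ as in section 2, both even, and a Feynman family. For integer $k$ the field is a section of $\bigoplus_rE_r\otimes\bigwedge^r\R^k$ over $M\times\R^k$, with free action
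$$\hat S_0=-\frac12\int\langle\phi,\hat P\phi\rangle,\qquad\hat P=P-\Delta_z .$$
For instance a one-form has $E_0=T^*M$ and $E_1=M\times\R$. The physical fields are the sections of $E_0$ over $M$. We also allow \emph{sources}, that is, fields whose legs are never paired. Signs follow the Koszul rule, and we make all functionals even by means of odd parameters.

A \emph{functional} of degree $n$ is a graded symmetric multilinear form in sections $\phi_1,\dots,\phi_n$ of the $E_r$, whose values are invariant functions of the vectors of $n$ legs of the corresponding ranks. The space $\Floc$ of \emph{local functionals} is spanned by the symmetrizations of the vertices
\begin{equation}\label{vertex}
N(q)\int_Mh\,D_1\phi_1\cdots D_n\phi_n\,dx .
\end{equation}
Here $N$ is a numerator, $h\in C_c^\infty(M)$, and the $D_j$ are differential operators. These are the Fourier transforms in $z$ of the $O(k)$ invariant, translation invariant polynomial Lagrangians given by one formula for all $k$. An element of $\Floc$ is determined by its values for large integer $k$.

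We write $F|_0$ for the value of a functional at $k=0$, $q=0$. It is an ordinary functional of the physical fields. The conjugate of $F$ is $F^*(k;\phi,p,w)=\overline{F(\bar k;\bar\phi,-p,w)}$, where $p$ and $w$ stand for the momenta and polarizations.

A connected pairing of some legs of $n$ vertices \eqref{vertex} is a diagram, with lines $(D\otimes D')G$. We test its amplitude against the functions $h$ and the unpaired factors $D_j\phi_j$, and obtain a functional. This functional depends only on the vertices as multilinear forms, since that is so for large $\re\lambda$. For $V\in\Floc$ define the formal series
$$\W(V)=\sum_{n\geqslant1}\frac{(i/\hbar)^{n-1}}{n!}\sum_\Gamma\hbar^{|\sE|}A_\Gamma,$$
where $\Gamma$ runs over the connected pairings of $n$ labelled copies of $V$. We extend $\W$ multilinearly to coefficients depending on $k$. Define $Z(V)$ and $\W^{\rm ren}(V)$ by the same sum, with $C_\Gamma$ and $R_\Gamma$ in place of $A_\Gamma$. A pair $(\Gamma,\gamma)$ is the same thing as a diagram whose vertices are the diagrams $\gamma_j$. Hence
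\begin{equation}\label{ren}
\W^{\rm ren}(V)=\W(Z(V)),\qquad Z(V)=V+\text{local pure poles}.
\end{equation}
Each diagram carries the power $\hbar^{L(\Gamma)}$. We order formal series by their total degree in $(V,\hbar)$, so that $\W(V)=V+{}$terms of higher order.

\begin{defi}
The \textbf{minimally subtracted time ordered products} are the symmetric multilinear maps $T$ on $\Floc$ with generating series
$$S(V)=T(\eV)=\exp\Big(\frac i\hbar\W^{\rm ren}(V)|_0\Big).$$
\end{defi}
Thus $T(F_1\otimes\dots\otimes F_n)$ is the sum, over all pairings, of $\hbar^{|\sE|}$ times the product of the $\mathcal R_\Gamma$ of the connected components. The operator product is
$$F\star F'=\sum_n\frac{\hbar^n}{n!}\big\langle F^{(n)},\omega(0)^{\otimes n}F'^{(n)}\big\rangle .$$

\subsection{Verification of the axioms.}
A \emph{morphism} of backgrounds is an isometric open embedding which preserves time orientation and has causally convex image, covered by bundle isomorphisms preserving the forms and $P$. Together with Theorem \ref{counter}, the next result is \textbf{Theorem \ref{B}}.

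\begin{thm}\label{axioms}
The products $T$ have the following properties.
\begin{enumerate}
\item \textbf{Field independence.} $T(F)=F|_0+O(\hbar)$ is local, and derivatives with respect to the physical field act on $T(F_1\otimes\dots\otimes F_n)$ by the Leibniz rule.
\item \textbf{Causality.} If the supports of the $F_i$, $i\in I$, do not meet the causal past of the supports of the other $F_j$, then
$$T(F_1\otimes\dots\otimes F_n)=T\Big(\bigotimes_{i\in I}F_i\Big)\star T\Big(\bigotimes_{j\notin I}F_j\Big).$$
\item \textbf{Microlocal spectrum condition.} Every covector in $WF(\mathcal R_\Gamma)$ is a sum of covectors of the Feynman relation of $M$, attached to edges of $\Gamma$.
\item \textbf{Local covariance.} $T$ commutes with morphisms when the Feynman family is pulled back. For another Feynman family $G+W$, it is replaced by $\exp\big(\frac\hbar2\langle W(0),\delta^2/\delta\phi^2\rangle\big)\circ T$.
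\item \textbf{Scaling.} For homogeneous numerators, $\mathcal R_\Gamma$ is homogeneous under $(g,P,m_0)\mapsto(c^{-2}g,c^2P,cm_0)$. It is a polynomial in $\log m_0$.
\item \textbf{Unitarity.} If $V^*=V$, then $S(V)^*\star S(V)=1$.
\end{enumerate}
\end{thm}
The exponential in (4) is the canonical isomorphism between the two $\star$ algebras. So (4) says that $T$ is a natural transformation, independent of all choices except $m_0$.

\begin{proof}
(1) The first claim follows from Theorem \ref{counter}(3) and the definition of $T$, since a diagram with one vertex has an amplitude which is a smooth function on $M$. A derivative in a physical direction marks an unpaired leg of rank $0$ and sets its momentum to zero. This commutes with \eqref{I} and with $\pp$.

(2) Apply \eqref{factor}, taking for $\gamma$ the edges which do not join $I$ to its complement. On the other edges $G(0)=\omega(0)$.

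(3) We know that $WF(\mathcal R_\Gamma)\subset\{\varepsilon\geqslant0\}$ for \emph{every} admissible pair. Near a point $x$ we may take for $f$ any linear function plus a positive definite quadratic form in normal coordinates. Thus $\nabla f(x)$ is arbitrary, and $\sum\xi_v=0$ over $(x,\dots,x)$. Such a covector is a sum of conormal covectors along a spanning tree. At a general point apply \eqref{factor}, taking for $\gamma$ the edges whose ends coincide.

(4) By causal convexity a Feynman family pulls back to a Feynman family, and the whole construction commutes with restriction. For the second claim, expand $\mathcal R_\Gamma$ multilinearly in $G+W$. Since $W$ is smoothing, \eqref{factor} shows that each edge carrying $W$, self-loops included, contributes the ordinary contraction with $W(0)$.

(5) The rescaled background has the Feynman family $c^{d-2}G(c^{-2}\mu)$. Rescale all momenta by $c$. The measure in \eqref{I} is unchanged, so $A_\Gamma$ is multiplied by a power of $c$ independent of $k$. By induction the same is true of $C_\Gamma$ and $R_\Gamma$. By Theorem \ref{counter}(1), $m_0$ enters $R_\Gamma$ only through the factors $m_0^{-kL(\Gamma/\gamma)}$. Its value at $k=0$ is therefore a polynomial in $\log m_0$.

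(6) Let $\mathcal C(V',V)$ be the sum over connected diagrams with $n'$ white vertices $-iV'/\hbar$ and $n$ black vertices $iV/\hbar$, with weights $\hbar^{|\sE|}/(n'!\,n!)$. The line is $G$ between black vertices, $\overline G$ between white ones, and $\omega(x,y)$ from a white $x$ to a black $y$.

Let $\gamma$ be the set of edges whose ends have the same color. By \eqref{nested}, the amplitude of a colored diagram is $I^\lambda_{\Gamma,\gamma}(u)$ for large $\re\lambda$, where each $u_j$ is an amplitude or a conjugate amplitude. Take $f=e^{-C\tau}$, and let the sum defining $\varepsilon$ run over the black vertices only. The tensor product of the $u_j$ is then tempered with wave front set in $\{\varepsilon\geqslant0\}$. By Proposition \ref{line} the lines $\omega$ are soft everywhere. So the proof of Lemma \ref{soft} applies, and $\mathcal C$ continues to $\lambda=0$.

We claim that $\mathcal C(V,V)=0$. For large $\re\lambda$ all lines are $C^\nu$ functions. Fix a configuration and a vertex $v$ at which $\tau$ is largest. The kernel $(\Delta^A)^\lambda(x,y)$ vanishes for $\tau(x)>\tau(y)$. By continuity it vanishes with its derivatives for $\tau(x)\geqslant\tau(y)$. The same holds for $(\Delta^R)^\lambda(y,x)$. By \eqref{imag}, changing the color of $v$ therefore changes no line at this configuration, not even a self-loop. It changes the sign of the vertex. So the colorings cancel in pairs, and the claim follows by continuation.

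Now write $Z=Z(V)$ with $V$ real. Regrouping as in \eqref{ren}, $\mathcal C(Z^*,Z)$ is a sum of terms $I_{\Gamma,\gamma}(u)$ in which each $u_j$ is $R_{\gamma_j}$ or its conjugate. Hence it is holomorphic at $k=0$, and
$$\exp\big(\mathcal C(Z^*,Z)|_0\big)=S(V)^*\star S(V).$$
Suppose $Z\neq Z^*$. As $\mathcal C(Z,Z)=0$, the lowest term of $\mathcal C(Z^*,Z)$ is that of $i(Z-Z^*)/\hbar$. This is a nonzero pure pole, a contradiction. So $Z=Z^*$ and $\mathcal C(Z^*,Z)=0$.
\end{proof}

\section{The quantum action principle.}

A \emph{local vector field} is a local functional $X=\int\langle\phi^\dagger,X(\phi)\rangle$ which is linear in a source $\phi^\dagger$ of the same type as $\phi$. For $F\in\Floc$, the derivative $X\cdot F$ is obtained by substituting $X(\phi)$ in each field leg of $F$ in turn. For any functional $Y$ linear in $\phi^\dagger$, local or not, $Y\cdot\hat S_0$ is obtained by setting $\phi^\dagger=-\hat P\phi$.

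\begin{lemm}\label{nok}
The functionals $X\cdot F$ and $X\cdot\hat S_0$ belong to $\Floc$. In particular their coefficients do not depend on $k$.
\end{lemm}
\begin{proof}
Only the trace on the substituted leg can produce $k$. Numerators are alternating in the polarizations of this leg, so they contain no scalar product of two of them. Each trace is thus of the form $(w\cdot a)(w'\cdot b)\mapsto a\cdot b$, where $a$ and $b$ are not traced.
\end{proof}

This lemma fails for symmetric tensors, since $\delta_{ab}\delta_{ab}=k$. That is why the proof of Theorem \ref{C} does not cover a dynamical metric.

\subsection{The regularized identity.}
Let $\langle F\rangle_V=\frac d{d\epsilon}\W(V+\epsilon F)|_{\epsilon=0}$. This is the sum of the connected diagrams with one vertex $F$.

\begin{prop}\label{SD}
As meromorphic functions of $k$,
$$\big\langle X\cdot(\hat S_0+V)\big\rangle_V=\langle X\rangle_V\cdot\hat S_0 .$$
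\end{prop}
\begin{proof}
The vertex $X\cdot\hat S_0$ has a distinguished leg $-\hat P\phi$. We sort the diagrams of $\langle X\cdot\hat S_0\rangle_V$ according to what happens to this leg.

\emph{Case 1: the leg is unpaired.} These diagrams add up to $\langle X\rangle_V\cdot\hat S_0$.

\emph{Case 2: it is joined by an edge $e$ to a copy of $V$.} Choose a spanning tree containing $e$, and keep $\re\lambda_{e'}$ large for $e'\neq e$. The other lines are then $C^\nu$ and give decay in all loop momenta, while $G_e^{\lambda_e}$ is bounded in $\Dp$ with its $\mu$ derivatives. So the integral converges and is holomorphic in $\lambda_e$ down to a neighborhood of $\lambda_e=0$. It coincides there with the continuation.

At $\lambda_e=0$ the edge contributes $-(P+p_e^2)G(p_e^2)=i\delta$. This contracts $e$ and substitutes $X(\phi)$ in a leg of $V$. The loop momenta are unchanged. The edge and the absorbed vertex together give the factor $\hbar\cdot i\cdot(i/\hbar)=-1$. After continuation in the other parameters, these diagrams add up to $-\langle X\cdot V\rangle_V$.

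\emph{Case 3: it belongs to a self-loop $e$.} We show that these diagrams vanish, which is the rule $\delta(0)=0$. By \eqref{nested} we may integrate over $p_e$ first. Write $\lambda$ for $\lambda_e$. For large $\re\lambda$, integration by parts in $s$ gives
$$(P+\mu)G^\lambda=\lambda H^{\lambda-1}+\big((P+\mu)W^\lambda-iB^\lambda\big).$$
The second term is smoothing and holomorphic in $\lambda$. It vanishes at $\lambda=0$ by \eqref{param}. By (D3), the first term contributes numerators with coefficients
$$\lambda\int_0^1s^{\lambda-(d+k)/2-n}\,b(s,x)\,ds,$$
up to entire factors, where $n$ is an integer and $b$ is smooth. If $d+k\notin2\mathbb Z$, the continuation of the integral is regular at $\lambda=0$. So this term vanishes too.
\end{proof}

\subsection{Proof of Theorem \ref{C}.}
Let $Z=Z(V)$, and let $Z'$ be the derivative of the map $Z$ at $V$. By \eqref{ren}, for every $F\in\Floc$ we have $Z'F=F+{}$local pure poles, and $\langle Z'F\rangle_Z$ is holomorphic at $k=0$. Moreover
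\begin{equation}\label{insertion}
T(\eV\otimes F)=S(V)\,\langle Z'F\rangle_Z|_0 .
\end{equation}
The functional $Z'X$ is again a local vector field. Consider the local functional
$$Y=(Z'X)\cdot(\hat S_0+Z)-Z'\big(X\cdot(\hat S_0+V)\big).$$
By Lemma \ref{nok}, each of its two terms equals $X\cdot(\hat S_0+V)$ plus pure poles. So $Y$ is a pure pole at each order. On the other hand, Proposition \ref{SD} applied to $Z'X$ and $Z$ gives
\begin{equation}\label{Y}
\langle Y\rangle_Z=\langle Z'X\rangle_Z\cdot\hat S_0-\big\langle Z'\big(X\cdot(\hat S_0+V)\big)\big\rangle_Z ,
\end{equation}
and the right hand side is holomorphic at $k=0$.

If $Y\neq0$, its lowest term is also the lowest term of $\langle Y\rangle_Z$. This term would be both holomorphic and a nonzero pure pole. Hence $Y=0$, and the right hand side of \eqref{Y} vanishes. Evaluate it at $k=0$, $q=0$, where $\hat P\phi$ becomes $P\phi$, and multiply by $S(V)$. By \eqref{insertion} we obtain \eqref{QAP}. \qed

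\medskip

If $V$ depends on antifields, regarded as sources, we may take for $X$ the derivative of $V$ with respect to them. Then \eqref{QAP} has the form of the anomalous master Ward identity of \cite{Ho,FR}, with the antibracket taken in $d+k$ dimensions and with no anomaly term.

\subsection{Ward identities.}
Let $V=\int\chi\mathcal L$ with $\chi\in C_c^\infty(M)$. Let $Q$ be a local transformation of the fields. We say that $Q$ is a \emph{symmetry in $d+k$ dimensions}, with current $J$, if Noether's identity
\begin{equation}\label{noether}
(hQ)\cdot(\hat S_0+V)=J(dh):=\int J^a\partial_ah
\end{equation}
holds in $\Floc$ for all $h\in C_c^\infty(M)$ such that $\chi=1$ near the support of $h$. It is enough to check \eqref{noether} on $M\times\R^k$ for large integers $k$, which is a classical computation.

\begin{coro}\label{ward}
For such $Q$ and $h$, and all $F_1,\dots,F_n\in\Floc$, the following holds on solutions of $P\phi=0$:
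$$T\big(\eV\otimes J(dh)\otimes F_1\otimes\dots\otimes F_n\big)=i\hbar\sum_{j=1}^nT\big(\eV\otimes F_1\otimes\dots\otimes(hQ)\cdot F_j\otimes\dots\otimes F_n\big).$$
In particular the interacting current $S(V)^{\star-1}\star T(\eV\otimes J^a(x))$ is conserved on shell in the interior of $\{\chi=1\}$.
\end{coro}
\begin{proof}
Apply \eqref{QAP} to $X=hQ$ and the interaction $V+\sum\epsilon_jF_j$, and take the coefficient of $\epsilon_1\cdots\epsilon_n$. For the last claim take $n=0$. Since $\omega(0)$ is a bisolution, the factor $P\phi$ in \eqref{QAP} is never contracted in a $\star$ product.
\end{proof}

\begin{ex}
Consider Yang--Mills theory with a compact gauge group, expanded around a Yang--Mills connection on $M$. The pull-back of this connection solves the equations on $M\times\R^k$. In the background Feynman gauge, with the auxiliary field eliminated, the quadratic action has the form $\hat S_0$. Here $E_0$ consists of $T^*M\otimes\mathrm{ad}$ and two odd copies of $\mathrm{ad}$, and $E_1=\mathrm{ad}$. The BRST transformation is a symmetry for every $k$. So Corollary \ref{ward} gives the conservation of the BRST current and the Slavnov--Taylor identities, with arbitrary composite insertions. This holds for every $d$. It remains true if we add to the interaction any gauge invariant polynomial in the field strength and its covariant derivatives, contracted with the metric.
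\end{ex}

\begin{ex}
Terms which vanish for $k=0$ cannot be dropped inside $T$. Take a scalar field with $d$ even. By (D3) and \eqref{K}, $\int\frac{d^k\ell}{(2\pi m_0)^k}\,\ell^2G(\ell^2;x,x)$ takes the value $-(4\pi)^{-d/2}a_{d/2}(x,x)$ at $k=0$. So \eqref{QAP} with $X=h\phi$ and $V=0$ reads
$$T(\phi P\phi)=\phi P\phi+\hbar(4\pi)^{-d/2}a_{d/2}(x,x).$$
The last term is the familiar local term behind the trace anomaly.
\end{ex}

\section{Dirac fields.}

Let $\mathsf D$ be a first order operator on a complex bundle, such that $P=\mathsf D^2$ is normally hyperbolic. We add odd fields $\psi,\bar\psi$ with the action
$$-\int\bar\psi\,(\mathsf D+\hat\gamma^a\partial_{z_a})\,\psi .$$
The $\hat\gamma^a$ generate the Clifford algebra of $\R^k$, with $(\hat\gamma\cdot p)^2=p^2$, and act on a separate tensor factor. For even $d$ and $\mathsf D=\gamma_5(\gamma^b\nabla_b+m)$, this is the prescription of 't Hooft and Veltman, with one factor $\gamma_5$ absorbed in $\bar\psi$.

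A numerator now includes a bijection between its $\bar\psi$ legs and its $\psi$ legs. Each such pair is called a \emph{chain}. We identify the Clifford algebra with $\bigoplus_r\bigwedge^r\R^k$, so that a chain carries a rank $r$ and $r$ alternating polarizations. Each numerator involves finitely many ranks. A spinor edge carries $(\mathsf D-i\hat\gamma\cdot p)G^\lambda(p^2)$. It joins two chains by the Clifford product. If it closes a chain, we take the component of rank $0$ of the product.

\begin{thm}
Theorems \ref{A}, \ref{B} and \ref{C} and Corollary \ref{ward} hold in the presence of Dirac fields, apart from the assertion of unitarity.
\end{thm}
\begin{proof}
\emph{Step 1: the propagator.} We need a Feynman family commuting with $\mathsf D$. Symmetry and \eqref{imag} are not required, as spinor edges are oriented and \eqref{imag} served only for unitarity. Let $\hat G'$ be an even, proper, invariant Feynman parametrix of $i\hat P$. By uniqueness $[\mathsf D,\hat G']$ is smooth. So $(\mathsf D-\partial_z)\hat G'$ is a two-sided parametrix of $i(\mathsf D+\partial_z)$.

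Correct it to a proper two-sided inverse $\Sigma$ as in Lemma \ref{exist}, using $(\mathsf D-\partial_z)\mathcal E_x$ in place of $\mathcal E_x$, and likewise in $y$. Let $\hat G$ be the proper kernel such that $-\partial_z\hat G$ is the odd part of $\Sigma$. Then $\hat G$ is even and $\hat G-\hat G'$ is smooth. The odd parts of the two equations for $\Sigma$ show that its even part equals both $\mathsf D\hat G$ and $\hat G\mathsf D$. Hence $\hat G$ commutes with $\mathsf D$, and $\hat P\hat G=-i\delta$.

\emph{Step 2: Part I and Theorem \ref{B}.} A Clifford product is a sum of antisymmetrized traces between polarizations of distinct factors, with coefficients independent of $k$. So the new operations are built from those of section 1. Lemma \ref{fubini} keeps its proof, because for integer $k$ the product is associative and its rank $0$ component is cyclic. The factors $\hat\gamma\cdot p$ are polynomial and do not affect any estimate. At $k=0$, $q=0$ only rank $0$ survives, and a spinor edge becomes the Dirac propagator $\mathsf DG(0)$. The proofs of sections 2 to 6 then apply as written.

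\emph{Step 3: Theorem \ref{C}.} Lemma \ref{nok} holds because numerators are alternating in the polarizations of a chain, and a substitution joins two different chains. In Proposition \ref{SD}, the operator $\mathsf D+i\hat\gamma\cdot p$ acts on the distinguished edge from the left or from the right. By Step 1 the result is $(P+p^2)G^\lambda(p^2)$ in both cases. The rest of section 7 is unchanged.
\end{proof}

In particular, the Ward identities of quantum electrodynamics and of quantum chromodynamics hold in minimal subtraction on every globally hyperbolic spin spacetime of even dimension. A chiral transformation does not satisfy \eqref{noether}. For it, \eqref{QAP} expresses the breaking, to all orders, as the insertion of an explicit classical term which vanishes at $k=0$.

\end{document}
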